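# De Caen's bound on Turán densities is not tight up to a constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $t(s,r)$ be the limiting minimum density of an $r$-uniform hypergraph in which every $s$ vertices contain an edge. Since 1983, the best general lower bound has been de Caen's inequality $t(s,r)\ge \binom{s-1}{r-1}^{-1}$. It is tight up to a constant factor when $r$ is bounded and when $s-r$ is bounded. We improve it by a factor $(\log L)^{1-o(1)}$, where $L=\min(r,s/r)$. We also prove $t(s,r)=O((s-r)\log r)/\binom sr$ for all $s>r\ge2$. As a result, both known bounds on Sidorenko's rescaled Turán density $t_*(r)$ improve by unbounded factors.

## 1. Introduction

An *$r$-graph* is a family of $r$-subsets of a vertex set. We write $\alpha(H)$ for its independence number and $\tau(H)$ for the least size of a set meeting every edge. Logarithms are natural.

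Let $T(n,s,r)$ be the least number of edges in an $n$-vertex $r$-graph with $\alpha(H)<s$, and put
$$t(s,r)=\lim_{n\to\infty}T(n,s,r)\Big/\binom nr .$$
Thus $1-t(s,r)$ is the Turán density of the complete $r$-graph on $s$ vertices. No value with $s>r\ge3$ is known. Sidorenko [1] studied the constants
$$t_*(r)=\lim_{s\to\infty}\frac{(s-1)^{r-1}}{r!}\,t(s,r)=\inf_s\frac{(s-1)^{r-1}}{r!}\,t(s,r).$$
He proved $t_*(4)<0.706335$ and asked how $t_*(r)$ behaves as $r$ grows, in particular whether it is bounded.

### Previous results

De Caen [2] proved that
$$t(s,r)\ge \binom{s-1}{r-1}^{-1}. \tag{1}$$
This has remained the best general lower bound; see [3, 4]. The known improvements concern particular small pairs $(s,r)$, as in [5], or lower-order terms when $s=r+1$, as in [6].

The bound (1) is exact for $r=2$. For bounded $r$ it has the right order, since $t(s,r)\le((r-1)/(s-1))^{r-1}$ (see [1]). Pikhurko [7] proved that it also has the right order when $R=s-r$ is bounded. Gao, Kuang, Pikhurko and Wang [8] improved his constants for $R=1,2$.

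For large $R$, the best general upper bound was
$$t(s,r)\binom sr\le(1+o(1))\,R\log\binom sr. \tag{2}$$
It is due to Sidorenko [9] and to Liu and Pikhurko [3], and uses a construction of Frankl and Rödl [10]. When $R\to\infty$ and $R=o(\sqrt r)$, the right side can be replaced by $(1+o(1))R\log R$ [3]. From (1) and (2) one obtains
$$1/r\le t_*(r)\le(1+o(1))\,r\log r .$$

These results leave open whether (1) gives the order of $t(s,r)$ for all $s$ and $r$. We show that it does not.

### New results

Write $g(L)=\log L/(\log\log L)^2$.

**Theorem 1.** *There are absolute constants $c>0$ and $L_0$ with the following property. If $L=\min(r,s/r)\ge L_0$ and $n\ge 2s$, then*
$$T(n,s,r)\ge c\,g(L)\,\frac{\binom nr}{\binom{s-1}{r-1}} .$$
*In particular, $t(s,r)\binom{s-1}{r-1}\to\infty$ whenever $r\to\infty$ and $s/r\to\infty$.*

**Theorem 2.** *There is an absolute constant $C$ such that, for all $s>r\ge2$,*
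$$t(s,r)\le C\,\frac{(s-r)\log r}{\binom sr}.$$

For $s\ge2r$, Theorem 2 improves (2) by a factor of order at least $r/\log r$.

**Corollary 3.** *As $r\to\infty$,*
$$\frac{c\log r}{r(\log\log r)^2}\le t_*(r)\le(2+o(1))\log r .$$

**Corollary 4.** *For all sufficiently large $r$, every $n$-vertex $r$-graph $H$ of average degree $d\ge3^r$ satisfies*
$$\alpha(H)\ge n\left(\frac{c\,g(r)}{d}\right)^{1/(r-1)} .$$

Spencer's classical bound [11] has a constant in place of $c\,g(r)$. The theorem of Ajtai, Komlós, Pintz, Spencer and Szemerédi [12] gains a logarithm of $d$, but assumes that there are no short cycles. Corollary 4 makes no assumption on cycles or codegrees.

### Outline of the proof of Theorem 1

An $r$-graph on $N$ vertices with maximum degree $d$ has $\tau\le (N/r)(\log d+1)$, by a standard random choice (compare [13]). Applied to a random induced subgraph on slightly more than $s$ vertices, this kind of estimate recovers (1) up to a constant. To gain a factor $K$, we must replace $\log d$ by $\log(d/K)$.

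Section 2 shows that a sparse random induced subgraph cannot be covered by its own edges more efficiently than by random $r$-sets. Hence, in a nearly regular subgraph, almost all pairs of edges through a vertex have small intersection. Section 3 shows that this property gives the required saving in $\tau$.

Two standard devices are used: regularization by deleting vertices of high degree (see, for example, [14]), and freezing weights at a threshold in a random process (see the discussion in [15]).

## 2. A nearly regular subgraph with small intersections

In Sections 2–4, $L$ is sufficiently large. The symbols $O$ and $o$ refer to $L\to\infty$ and are uniform in all other parameters. Set
$$\delta=L^{-1/100},\qquad x=\delta^{-2},\qquad \varepsilon=\delta^3,\qquad \eta=\delta^4,\qquad \gamma=\eta^3,$$
$$j=\left\lfloor\frac{\log L}{1000\log\log L}\right\rfloor,\qquad K=\frac{j}{4\log j}.$$
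Then $K=\Theta(g(L))$ and
$$(16j)^{2j}\le\delta^{-1/5-o(1)}. \tag{3}$$

Let $H$ be an $r$-graph on $n\ge2s$ vertices with $\alpha(H)<s$, where $\min(r,s/r)=L$. Define $D$ by
$$|H|=D\binom nr\Big/\binom{s-1}{r-1}.$$
We must prove $D=\Omega(K)$, so we may assume $D\le\log L$. Put
$$N=s+\lceil xs/r\rceil,\qquad p=r/N,\qquad X=(N-s)p .$$
Then $p\le1/L$, $N=(1+O(x/L))s$ and $X=(1+o(1))x$. An $r$-graph $G$ on $N$ vertices has average degree $p|G|$.

**Lemma 5.** *There is an $N$-set $V$ such that the induced subgraph $G_0=H[V]$ satisfies $p|G_0|\le5D\exp(X)$ and*
$$\Big|\bigcup_{f\in F}f\Big|\le N\big(1-\exp(-p|F|)+\gamma\big)\qquad\text{for every }F\subseteq G_0. \tag{4}$$

*Proof.* For $s\le u\le2s$, the subgraph induced by a uniformly random $u$-set has expected average degree
$$D\,\frac{\binom{u-1}{r-1}}{\binom{s-1}{r-1}}=D\prod_{i=s}^{u-1}\frac{i}{i-r+1}\le D\exp\big((u-s)p\,(1+O(x/L))\big). \tag{5}$$
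Here we used $r/(s-r)=p(1+O(x/L))$.

Let $h=\lceil N/\sqrt L\rceil$. Then $N+h\le2s$ and $hp\ge\sqrt L$. Choose a uniformly random $(N+h)$-set $B$, and obtain $V$ by deleting a uniformly random $h$-subset of $B$. By (5) and Markov's inequality, each of
$$p|H[V]|\le5D\exp(X),\qquad p|H[B]|\le\exp\big(hp(1+\gamma/2)\big)$$
holds with probability at least $3/4$. For the second inequality we used $x+\log L=o(\gamma hp)$ and $x/L=o(\gamma)$.

Fix $B$ satisfying the second inequality. For $k\ge\gamma/p$, the number of $k$-edge subfamilies of $H[B]$ is at most
$$(3|H[B]|/k)^k\le(3p|H[B]|/\gamma)^k\le\exp\big(khp(1+\gamma)\big).$$
Call such a subfamily *wide* if its union has size
$$u>(N+h)\big(1-\exp(-kp(1+2\gamma))\big).$$
The union of a given wide subfamily lies in $V$ with probability at most
$$\big(1-u/(N+h)\big)^h\le\exp\big(-khp(1+2\gamma)\big).$$
So $H[V]$ contains a wide subfamily with probability at most $\sum_{k\ge1}\exp(-khp\gamma)=o(1)$.

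We can therefore choose $V$ so that $p|H[V]|\le5D\exp(X)$ and $H[V]$ has no wide subfamily. If $|F|=k\ge\gamma/p$, the union of $F$ has size at most
$$h+N\big(1-\exp(-kp)+2\gamma kp\exp(-kp)\big)\le N\big(1-\exp(-kp)+\gamma\big),$$
because $2a\exp(-a)<3/4$ for $a\ge0$ and $h/N=o(\gamma)$. If $k<\gamma/p$, the union has size at most $kr<\gamma N$. ∎

**Lemma 6.** *There are $y\in[1,X]$ and $G\subseteq G_0$, with vertex set $V$ and maximum degree $d$, such that*
$$p\,\tau(G)\ge y,\qquad p|G|\ge(1-\delta)d,\qquad d\le10D\exp(y)\le\exp(2x).$$

*Proof.* Since $\alpha(G_0)<s$, we have $p\,\tau(G_0)\ge X$. As long as $G_i$ has a vertex of degree greater than $(1+\delta)p|G_i|$, delete all edges through one such vertex to obtain $G_{i+1}$. Then
$$p|G_i|\le5D\exp\big(X-(1+\delta)pi\big),\qquad p\,\tau(G_i)\ge X-pi .$$
If the process reached $i=\lfloor(X-1)/p\rfloor$, we would have
$$1\le p\,\tau(G_i)\le p|G_i|\le5D\exp\big(2-\delta(X-2)\big)=o(1).$$
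So it stops at a smaller $i$. Take $G=G_i$ and $y=X-pi$. The stopping condition $d\le(1+\delta)p|G|$ gives the remaining inequalities. ∎

Call two edges $e,f$ *light* (with each other) if $|e\cap f|\le\varepsilon r$, and *heavy* otherwise. Every edge is heavy with itself. Let
$$\Lambda=\frac1N\sum_{\substack{(e,f)\in G^2\\ e,f\text{ light}}}|e\cap f| .$$
This is the average number of ordered light pairs through a vertex.

**Lemma 7.** $\Lambda\ge(1-5\delta)d^2$.

*Proof.* For every edge $e$ we have $\sum_f|e\cap f|\le rd$. So $e$ is heavy with at most $d/\varepsilon$ edges.

Sample the edges of $G$ independently with probability $\eta/d$. Let $F$ consist of the sampled edges that are heavy with no other sampled edge. Each edge belongs to $F$ with probability at least $(\eta/d)(1-\eta/\varepsilon)=(\eta/d)(1-\delta)$. Hence $\lambda=\mathbb E\,p|F|$ satisfies
$$(1-\delta)^2\eta\le\lambda\le\eta .$$

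Any two distinct members of $F$ are light. Bonferroni's inequality, (4) and Jensen's inequality give
$$\lambda-\frac{\eta^2\Lambda}{2d^2}\le\frac1N\,\mathbb E\Big|\bigcup_{f\in F}f\Big|\le1-\exp(-\lambda)+\gamma\le\lambda-\frac{\lambda^2}2+\frac{\lambda^3}6+\eta^3 .$$
Therefore $\Lambda/d^2\ge(1-\delta)^4-3\eta\ge1-5\delta$. ∎

## 3. A small transversal

**Proposition 8.** *Let $G$ be an $r$-graph on an $N$-set $V$, with $p=r/N\le1/L$. Suppose its maximum degree $d$ satisfies $1\le d\le\exp(2x)$, and that $\Lambda\ge(1-5\delta)d^2$. Then*
$$p\,\tau(G)\le\log(d/K)+4 .$$

We first choose random vertices until the expected degree of the remaining edges is about $K$. We then choose vertices with a strong bias towards those lying in $j+1$ remaining edges that are pairwise light. Rare heavy pairs could create large correlations during the first stage, and we control these by freezing.

### 3.1. The process

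Since $\Lambda\le d(d-1)$, we have $d\ge1/(5\delta)>K$. Put $\rho=1-p$, and let $m$ be the least integer for which $\kappa=d\rho^m$ is at most $K$. Then
$$K/2\le\kappa\le K,\qquad mp\le\log(d/K)+p\le2x,\qquad |G|\rho^m\le\kappa/p. \tag{6}$$

Fix an order on $V$. At time $0$, every edge $f$ is *active* and has weight $W_f(0)=\rho^m$. The *load* of a vertex is the total weight of the active edges through it. For $i=1,\dots,m$, step $i$ has two parts.

1. Choose $z_i\in V$ uniformly and independently of the earlier choices. Every active edge containing $z_i$ becomes *dead* and gets weight $0$. The weight of every other active edge is divided by $\rho$.
2. While some vertex has load greater than $K$, add the first such vertex to a set $Z$ (initially empty), and make all active edges through it *frozen*.

Dead and frozen edges are no longer active, and their weights never change again. Write $W_f(i)$ for the weight at time $i$, that is, after step $i$. Let $\mathcal F_i$ be the σ-field generated by $z_1,\dots,z_i$. At each time $0,\dots,m$, all loads are at most $K$.

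An edge that is active at time $m$ is a *survivor*, and it has weight $1$. Every other edge meets $\{z_1,\dots,z_m\}\cup Z$.

Each $W_f$ is a martingale, and each vertex of $Z$ freezes weight greater than $K$. So by (6),
$$\mathbb E|Z|\le|G|\rho^m/K\le1/p. \tag{7}$$

For an edge $e$, let $\mathbb P_e$ and $\mathbb E_e$ denote probability and expectation conditioned on $z_1,\dots,z_m\notin e$. This event has probability $\rho^m$, and it holds whenever $e$ survives. Under $\mathbb P_e$, the $z_i$ are independent and uniform on $V\setminus e$.

For a tuple $I$ of edges, put $W_I(i)=\prod_{f\in I}W_f(i)$.

**Claim A.** *There is $\xi=O(j^2\varepsilon p)$ such that every tuple $I$ of at most $j+1$ pairwise light edges satisfies*
$$\big|\mathbb E[W_I(i+1)\mid\mathcal F_i]-W_I(i)\big|\le\xi\,W_I(i).$$
*The same holds with $\mathbb E_e$ in place of $\mathbb E$, provided every member of $I$ is light with $e$.*

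*Proof.* Suppose $a$ members of $I$ are active at time $i$, and let $U$ be their union. Then $W_I(i+1)$ equals $\rho^{-a}W_I(i)$ if $z_{i+1}\notin U$, and equals $0$ otherwise.

By lightness, $|U|=ar+O(j^2\varepsilon r)$. In the second case of the claim, the same estimate holds for $|U\setminus e|$. Since $p\le\varepsilon$, in both cases the probability that $z_{i+1}\notin U$ is $1-ap+O(j^2\varepsilon p)$. Finally, $\rho^a=1-ap+O(j^2p^2)$ and $\rho^a\ge1/2$. ∎

By (6), $m\xi=O(j^2\delta)=o(1)$. In particular,
$$(1+\xi)^m\le2. \tag{8}$$

### 3.2. Vertex scores

Let $\mathcal I(v)$ be the set of ordered $(j+1)$-tuples of pairwise light edges through $v$. Define
$$\phi_v=\kappa^{-(j+1)}\sum_{I\in\mathcal I(v)}W_I(m).$$
Since $|\mathcal I(v)|\le d^{j+1}$, Claim A and (8) give
$$\mathbb E\,\phi_v\le2. \tag{9}$$

We will show that the average score on a typical survivor is much larger. For $v\in e$, let $\mathcal J(e,v)$ be the set of ordered $j$-tuples $I$ with $(e,I)\in\mathcal I(v)$. Put
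$$S_e(i)=\frac1{r\kappa^j}\sum_{v\in e}\ \sum_{I\in\mathcal J(e,v)}W_I(i).$$
A survivor $e$ has weight $1$ and can be inserted into $I$ in $j+1$ positions. Hence
$$\frac1r\sum_{v\in e}\phi_v\ge\frac{j+1}{\kappa}\,S_e(m)\qquad\text{for every survivor }e. \tag{10}$$

Note that $S_e(0)\le1$. Call $e$ *bad* if $S_e(0)<1/2$.

**Claim B.** *There are at most $10j^2\delta d/p$ bad edges.*

*Proof.* List the edges through each vertex in $d$ slots, some of which may be empty. Choose a uniformly random vertex, and then choose $j+1$ of its slots independently and uniformly. Any two of these choices give a light pair of edges with probability $\Lambda/d^2\ge1-5\delta$. By the union bound,
$$\sum_v|\mathcal I(v)|\ge(1-5j^2\delta)Nd^{j+1}.$$
It follows that
$$\sum_eS_e(0)=\frac1{rd^j}\sum_v|\mathcal I(v)|\ge(1-5j^2\delta)\frac dp .$$
Since $|G|\le d/p$, we get $\sum_e(1-S_e(0))\le5j^2\delta d/p$. All terms are nonnegative, and each bad edge contributes more than $1/2$. ∎

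### 3.3. Concentration

Fix an edge $e$. For $v\in e$, let $Y_v(i)$ be the total weight at time $i$ of all edges through $v$ that are light with $e$. Frozen edges are included.

**Claim C.** *For every integer $k\ge1$ and every $i\le m$, we have $\mathbb E_e\,Y_v(i)^k\le k!\,(4K)^k$.*

*Proof.* We use the standard moment argument for increasing processes. The case $i=0$ is clear, so let $i\ge1$. Consider only edges through $v$ that are light with $e$.

For $1\le l<i$, let $b_l$ be the total weight of those frozen in step $l$. Let $b_i$ be the total weight at time $i$ of those that were active at time $i-1$. Each $b_l$ is nonnegative and $\mathcal F_l$-measurable, and $Y_v(i)=b_1+\dots+b_i$.

The sum $b_l+\dots+b_i$ is the total weight at time $i$ of the edges that were active at time $l-1$. At time $l$, these edges have total weight at most $K/\rho\le2K$. Claim A for single edges and (8) now give
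$$\mathbb E_e[b_l+\dots+b_i\mid\mathcal F_l]\le4K .$$
We also have
$$Y_v(i)^k\le k!\sum_{l_1\le\dots\le l_k}b_{l_1}\cdots b_{l_k}.$$
Take expectations and sum over $l_k$ first, conditioning on $\mathcal F_{l_{k-1}}$. Then sum over $l_{k-1}$, and so on. Each of the $k$ summations contributes a factor of at most $4K$. ∎

**Claim D.** $\mathbb P_e\big(|S_e(m)-S_e(0)|>1/4\big)\le\delta^{1/2}$.

*Proof.* Write $S=S_e$, and let
$$\Delta_i=\mathbb E_e[S(i+1)-S(i)\mid\mathcal F_i].$$
By Claim A and (8), $|\Delta_i|\le\xi S(i)$ and $\mathbb E_eS(i)\le2$. Hence
$$\mathbb E_e\sum_{i<m}|\Delta_i|\le2m\xi=O(j^2\delta). \tag{11}$$

Next we bound the conditional variances. Condition on $\mathcal F_i$. For $v\in e$ and $z\notin e$, let $A(v,z)$ be the total weight of the active edges that are light with $e$ and contain both $v$ and $z$. All loads are at most $K$, so
$$\sum_{v\in e}A(v,z)\le\varepsilon rK,\qquad \sum_{z\notin e}A(v,z)\le rK. \tag{12}$$

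Let $\widetilde S$ be the value that $S(i+1)$ would have if every active weight were divided by $\rho$ and no edge died. It is $\mathcal F_i$-measurable. We have $S(i+1)=\widetilde S-\ell(z_{i+1})$, where $\ell(z)$ is the contribution to $\widetilde S$ of the tuples containing an active edge through $z$. Since $\rho^{-j}\le2$,
$$0\le\ell(z)\le\frac{2j}{r\kappa^j}\sum_{v\in e}A(v,z)\,Y_v(i)^{j-1}.$$
Cauchy–Schwarz and the first inequality in (12) give
$$\ell(z)^2\le\frac{4j^2\varepsilon K}{r\kappa^{2j}}\sum_{v\in e}A(v,z)\,Y_v(i)^{2j-2}.$$
Average over the $N-r\ge N/2$ choices of $z$ and use the second inequality in (12):
$$\operatorname{Var}_e\big(S(i+1)\mid\mathcal F_i\big)\le\frac{8j^2\varepsilon K^2}{N\kappa^{2j}}\sum_{v\in e}Y_v(i)^{2j-2}.$$
By Claim C and $\kappa\ge K/2$, the expectation of the right side is at most
$$8j^2\varepsilon p\,K^2\kappa^{-2j}(2j-2)!\,(4K)^{2j-2}\le\varepsilon p\,(16j)^{2j}.$$

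Martingale differences are orthogonal, and $m\varepsilon p\le2\delta$. So by (3),
$$\mathbb E_e\Big(S(m)-S(0)-\sum_{i<m}\Delta_i\Big)^2\le2\delta\,(16j)^{2j}\le\delta^{4/5-o(1)}. \tag{13}$$
Apply Markov's inequality to (11) and Chebyshev's inequality to (13), each with threshold $1/8$. The two probabilities add up to $o(\delta^{1/2})$. ∎

### 3.4. Proof of Proposition 8

After the process ends, form a set $Z'$ by including each vertex $v$ independently with probability $1-\exp(-\phi_v/r)$. By (9),
$$\mathbb E|Z'|\le2N/r=2/p .$$

Condition on the process. By (10), a survivor $e$ with $S_e(m)\ge1/4$ misses $Z'$ with probability at most
$$\exp\big(-j/(4K)\big)=1/j .$$
By Claim D, an edge that is not bad therefore survives and misses $Z'$ with probability at most $\rho^m(\delta^{1/2}+1/j)$. A bad edge survives with probability at most $\rho^m$. By Claim B and (6), the expected number of survivors that miss $Z'$ is at most
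$$\frac Kp\Big(10j^2\delta+\delta^{1/2}+\frac1j\Big)=o(1/p).$$

Take one vertex from each such survivor, and add $z_1,\dots,z_m$ and all vertices of $Z\cup Z'$. The resulting set meets every edge of $G$. Taking expectations and using (6) and (7), we obtain
$$p\,\tau(G)\le\log(d/K)+p+1+2+o(1)\le\log(d/K)+4 .\qquad∎$$

## 4. The lower bounds

*Proof of Theorem 1.* Take $G$ and $y$ from Lemma 6. By Lemma 7, Proposition 8 applies to $G$. Hence
$$y\le p\,\tau(G)\le\log(d/K)+4\le y+\log(10D/K)+4 .$$
So $D\ge\exp(-4)K/10=\Omega(g(L))$. ∎

For fixed $r$, we have $t_*(r)=r^{-1}\lim_{s\to\infty}t(s,r)\binom{s-1}{r-1}$. The lower bound in Corollary 3 follows.

*Proof of Corollary 4.* Write $\alpha=\alpha(H)$. If $\alpha\ge n/2$, we are done, because $c\,g(r)/3^r\le2^{1-r}$ for large $r$.

Otherwise, take $k$ disjoint copies of $H$ and put $s=k\alpha+1$. For large $k$, we have $kn\ge2s$ and $\min(r,s/r)=r$. The average degree is still $d$, so Theorem 1 gives
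$$d\ge c\,g(r)\binom{kn-1}{r-1}\Big/\binom{k\alpha}{r-1}.$$
Letting $k\to\infty$ gives $d\ge c\,g(r)(n/\alpha)^{r-1}$. ∎

## 5. The upper bounds

The construction of Frankl and Rödl [10] blows up a finite system and adds every $r$-set that meets some part twice. To make these extra edges cheap, the number of parts must be very large. We instead use the pairs inside parts as pieces of edges, which allows far fewer parts.

**Lemma 9.** *Let $s>r\ge2$ and $R=s-r$, and let $q\ge3s$ be an integer. Then*
$$t(s,r)\binom sr\le M\exp\Big(\frac{s^2}{2q}\Big),\qquad\text{where } M=1+\log\binom qR .$$

*Proof.* For each $0\le b\le r$, we first choose a family $\mathcal C_b$ of $b$-subsets of $[q]$ such that every $(b+R)$-subset of $[q]$ contains a member of $\mathcal C_b$, and
$$|\mathcal C_b|\le M\binom qb\Big/\binom{b+R}b. \tag{14}$$

If $M\ge\binom{b+R}b$, take all $b$-sets. This case includes $b=0$ and $b=1$, since $\binom qR\ge3^R$.

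Otherwise, take each $b$-set independently with probability $(M-1)/\binom{b+R}b$. Then add one $b$-subset of each $(b+R)$-set that contains no chosen set. The expected number of added sets is at most
$$\binom q{b+R}\Big/\binom qR\le\binom qb\Big/\binom{b+R}b ,$$
so some outcome satisfies (14).

Now colour $n$ vertices independently and uniformly with colours from $[q]$. Declare an $r$-set to be an edge if, for some $0\le i\le r/2$, it can be partitioned into

- $i$ monochromatic pairs, and
- $r-2i$ vertices whose colours are distinct and form a member of $\mathcal C_{r-2i}$.

Every $s$-set contains an edge. To see this, remove disjoint monochromatic pairs from it until either $\lfloor r/2\rfloor$ pairs have been removed or the remaining vertices have distinct colours. In the first case the pairs form an edge, together with any one further vertex if $r$ is odd. In the second case, suppose $i$ pairs were removed. The remaining $r-2i+R$ colours contain a member of $\mathcal C_{r-2i}$, which again gives an edge.

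Write $(a)_k=a(a-1)\cdots(a-k+1)$. By (14), a given $r$-set is an edge with probability at most
$$\sum_{i\le r/2}\frac{(r)_{2i}}{(2q)^i\,i!}\cdot\frac{M}{\binom{s-2i}{r-2i}}
=\frac M{\binom sr}\sum_{i\le r/2}\frac{(s)_{2i}}{(2q)^i\,i!}
\le\frac M{\binom sr}\exp\Big(\frac{s^2}{2q}\Big).$$
Some colouring gives at most this edge density. Let $n\to\infty$. ∎

*Proof of Theorem 2.* Lemma 9 with $q=s^2$ gives $t(s,r)\binom sr=O(R\log s)$. This proves the theorem for $s\le r^3$.

For $s>r^3$, put $a=r^2$ and $k=\lfloor(s-1)/a\rfloor\ge r$. Taking $k$ disjoint copies of a system, as in [1], gives
$$t(s,r)\le t(ka+1,r)\le k^{1-r}\,t(a+1,r).$$
Since $\binom{a+1}r\ge a^r/(4\,r!)$, the case already proved gives
$$t(s,r)=O(\log r)\,r!\,(ka)^{1-r}.$$
Also $s\le(1+1/r)ka$, so $(ka)^{1-r}\le3s^{1-r}$. Therefore $t(s,r)=O(s\log r)/\binom sr$. As $s\le2R$, the theorem follows. ∎

*Proof of the upper bound in Corollary 3.* In Lemma 9, take $s=\lceil r^2\log r\rceil$ and $q=\lceil s^2\log r\rceil$. As $r\to\infty$,
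$$\binom sr=(1+o(1))\frac{s^r}{r!},\qquad \exp\Big(\frac{s^2}{2q}\Big)=1+o(1),$$
and $M\le1+R\log(3q/R)\le(2+o(1))\,s\log r$. Hence
$$t_*(r)\le\frac{(s-1)^{r-1}}{r!}\,t(s,r)\le(2+o(1))\log r .\qquad∎$$

## 6. What remains open

Corollary 3 does not decide whether $t_*(r)$ is bounded, though it shows that any growth is at most logarithmic. Theorem 1 needs $L$ to be very large, so it says nothing about small uniformities. It also leaves open the range where $s/r$ is bounded. Does $t(s,r)\binom{s-1}{r-1}$ tend to infinity whenever both $r$ and $s-r$ do?

## References

1. A. Sidorenko, On Turán numbers of the complete 4-graphs, *Discrete Math.* 344 (2021).
2. D. de Caen, Extension of a theorem of Moon and Moser on complete subgraphs, *Ars Combin.* 16 (1983), 5–10.
3. X. Liu and O. Pikhurko, A note on the minimum size of Turán systems, *Electron. J. Combin.* 33 (2026), P1.4.
4. S. Chen, X. Hou and X. Liu, Improved Sidorenko bound for hypergraph Turán densities, arXiv:2610.18944.
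5. G. Jeong, S. Park, S. Im, J. Lee and H. Yang, A new upper bound for the Turán density of the tetrahedron, arXiv:2609.27495.
6. L. Lu and Y. Zhao, An exact result for hypergraphs and upper bounds for the Turán density of $K^r_{r+1}$, *SIAM J. Discrete Math.* 23 (2009).
7. O. Pikhurko, Constructions of Turán systems that are tight up to a multiplicative constant, arXiv:2406.07443.
8. J. Gao, P. Kuang, O. Pikhurko and Y. Wang, An improved bound on the minimum size of Turán $(r+1,r)$-systems, arXiv:2608.23967.
9. A. Sidorenko, Upper bounds for Turán numbers, *J. Combin. Theory Ser. A* 77 (1997).
10. P. Frankl and V. Rödl, Lower bounds for Turán's problem, *Graphs Combin.* 1 (1985).
11. J. Spencer, Turán's theorem for $k$-graphs, *Discrete Math.* 2 (1972).
12. M. Ajtai, J. Komlós, J. Pintz, J. Spencer and E. Szemerédi, Extremal uncrowded hypergraphs, *J. Combin. Theory Ser. A* 32 (1982).
13. N. Alon, Transversal numbers of uniform hypergraphs, *Graphs Combin.* 6 (1990).
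14. J. Yu and J. Zhang, Hypergraph independence bounds: from maximum degree to average degree, arXiv:2604.28046.
15. A. Dhawan, L. Li, A. Methuku, M.-Q. Vo and K. Yuan, Random independent sets in uncrowded hypergraphs, arXiv:2610.08707.
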